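# Sequences of solutions to tamed Fueter equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT: The Fueter equation is a first order equation for a map from a manifold of dimension 3 or 4 to a manifold with three anticommuting almost complex structures. The known compactness theorem for it assumes a hyperkähler target, because its proof rests on a monotonicity formula. This paper proves a compactness theorem when the almost complex structures are only tamed by closed 2-forms: a sequence of solutions with bounded energy has a subsequence that converges smoothly off a closed, rectifiable set of codimension 2. The theorem allows the boundary conditions of holomorphic Floer theory, and its interior version holds for every tamed, quasilinear first order system. Examples show that the underlying small energy estimate fails without taming, and that with taming the bubbles need not be spheres.

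## 1. Introduction

Let $X$ be a Riemannian manifold of dimension $n\in\{3,4\}$ with an orthonormal frame $v_1,\dots,v_n$. Let $M$ be a smooth manifold and $M_0\subset M$ a compact set. Suppose that $I_1,I_2,I_3$ are almost complex structures on $M$ with $I_1I_2=-I_2I_1=I_3$, and that $f$ is a vector field on $M$. All four may depend smoothly on a point of $X$. Put $I_4=1$. The Fueter equation for $u:X\to M$ is

$$\sum_{a=1}^n I_a(x,u)\,du(v_a)=f(x,u).\tag{1.1}$$

The results below are local in $X$. They therefore apply to Fueter sections of fiber bundles, as in [DS] and [Wa], and the global frame is no restriction.

When $n=3$, the manifold $X$ may have a boundary, with $v_3$ normal to it. In that case fix a properly embedded submanifold $L\subset M$ and a complement $N$ to $TL$ in $TM|_L$, and assume that $I_3TL=TL$ and $I_1TL=N$ for all $x\in\partial X$. The boundary condition is

$$u(\partial X)\subset L.\tag{1.2}$$

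This is the type of condition used by Doan and Rezchikov [DR]. A *solution* means a smooth map with image in $M_0$ that obeys (1.1) and (1.2). Its *energy* is the integral of $|du|^2$.

Call the equation *tamed* if for each $x\in X$ there are closed 2-forms $\{\Omega_{ab}\}_{a<b}$ on $M$ such that

$$\sum_{a<b}\Omega_{ab}(\xi_a,\xi_b)>0\quad\text{whenever}\quad\sum_aI_a(x,p)\xi_a=0,\tag{1.3}$$

for $p\in M_0$ and vectors $\xi_1,\dots,\xi_n\in T_pM$ that are not all zero. If $x\in\partial X$, then $\Omega_{13}$ and $\Omega_{23}$ must also pull back to zero on $L$. This is a pointwise form of the taming condition of [DR], which is modeled on Gromov's [Gr].

A hyperkähler structure is tamed by its Kähler forms, and $L$ can then be any complex Lagrangian. Condition (1.3) survives every $C^0$-small change of the $I_a$, whereas the hyperkähler condition is rigid. For hyperkähler targets the following is known. It builds on Lin's work [Li] on harmonic maps.

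**Theorem 1.1** (Walpuski [Wa], Bellettini and Tian [BT]): *Suppose that $\partial X=\emptyset$, that $f=0$, and that $(M,I_1,I_2,I_3)$ is compact and hyperkähler. A sequence of solutions with bounded energy has a subsequence that converges smoothly off a closed, $(n-2)$-rectifiable set of locally finite $(n-2)$-dimensional measure. A holomorphic sphere bubbles off at almost every point of this set.*

The proof needs an energy bound on one ball to pass to all smaller balls. This comes from a monotonicity formula, which uses the exact identity between the energy density and the pull-backs of the Kähler forms. Taming gives only an inequality. Asselle and Brilleslijper [AB] point out that the proof of the monotonicity formula breaks down for targets that are not hyperkähler, and that no compactness theory is available for them.

The main theorem of this paper supplies such a theory for all tamed equations. It uses $\mathcal H^{n-2}$ for Hausdorff measure.

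**Theorem 1.2**: *Suppose that (1.1) is tamed, and let $\{u_\nu\}$ be a sequence of solutions whose energies are bounded on each compact set. After passing to a subsequence, there are a closed set $S\subset X$ and a solution $u$ on $X-S$ with these properties.*

- *The maps $u_\nu$ converge to $u$ in $C^\infty$ on compact subsets of $X-S$, up to the boundary.*
- *The set $S$ is $(n-2)$-rectifiable and has locally finite $\mathcal H^{n-2}$ measure.*
- *The measures $|du_\nu|^2\,d\mathrm{vol}$ converge to $|du|^2\,d\mathrm{vol}+\theta\,\mathcal H^{n-2}|_S$, where $\theta$ is locally bounded away from zero.*
- *For almost every $x\in S-\partial X$, let $\varpi(x)$ be a unit 2-form whose kernel is the tangent space of $S$. There is a class $\alpha(x)\in H_2(M;\mathbb R)$, represented by a map from the 2-sphere, such that*
$$u_\nu^*\Omega\rightharpoonup u^*\Omega+\langle\Omega,\alpha\rangle\,\varpi\,\mathcal H^{n-2}|_S\quad\text{on }X-\partial X$$
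*for every closed 2-form $\Omega$. The forms in (1.3) obey $\sum_{a<b}\varpi(v_a,v_b)\langle\Omega_{ab},\alpha\rangle>0$.*

*In particular, if $\partial X=\emptyset$ and the taming forms vanish on $\pi_2(M)$, then $\mathcal H^{n-2}(S)=0$ and the convergence is strong in $L^2_{1;loc}$.*

Theorem 1.2 is derived from a small energy estimate.

**Theorem 1.3**: *Suppose that (1.1) is tamed. Each point of $X$ has a neighborhood and a number $\kappa>1$ for which the following holds. If $x$ is in this neighborhood, if $r<1/\kappa$, and if $u$ is a solution with $r^{2-n}\int_{B(x,r)}|du|^2<1/\kappa$, then $|du|\le\kappa/r$ on $B(x,r/2)$.*

REMARK 1: The spheres of Theorem 1.1 are replaced by homology classes, and this is unavoidable. Section 7c gives a tamed sequence that concentrates on a line although no rescaling of it converges to a sphere. Section 7b shows that Theorem 1.3 is false without taming.

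REMARK 2: The energy bound is sometimes automatic. If $X$ is a flat torus with a parallel frame and the $\Omega_{ab}$ do not depend on $x$, then integrating (2.3) below bounds the energy in terms of the homotopy class. See [DR] for energy bounds on strips.

REMARK 3: Theorem 1.2 does not assert that $u$ extends smoothly across $S$. The role of singular solutions in the Floer theories of [HNS], [DR] and [AB] is not addressed here.

REMARK 4: Section 7a extends the interior versions of Theorems 1.2 and 1.3 to all tamed systems $A(x,u)\,du=f(x,u)$ in all dimensions $n\ge3$.

### a) Outline of the proof

The strategy comes from Taubes' paper [T] on the Vafa-Witten equations, where a monotonicity formula is also unavailable. Taubes works with the integral of the energy density against a Green's function. The small components of his field have nearly subharmonic norms, and this bounds their share of the integral. The first order equation then bounds the share of the remaining component by theirs.

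Here the energy is divided according to the value of $u$. Suppose that $u$ is close on average to a point $p\in M$. Where $u$ is near $p$, its squared distance from $p$ is nearly subharmonic (Section 2). Section 3 uses the first order equation to show that the region where $u$ is far from $p$ carries an arbitrarily small fraction of the energy. This is the main new step. The energy of that region is bounded by the flux of closed 2-forms that vanish near $p$, and on most 2-dimensional slices this flux is a topological invariant that is too small to be nonzero.

Section 4 combines the two facts to bound the Green's function integral, and hence the energy on all smaller balls. Section 5 deduces Theorem 1.3, and Section 6 deduces Theorem 1.2.

Other borrowed ideas are these. That slices of a closed form vary with bounded variation is an observation of Jerrard and Soner [JS] and of Ambrosio and Kirchheim [AK]. Lemma 6.1 goes back to Federer and Fleming [FF]. The description of concentration by spherical homology classes is familiar from Cartesian currents [GMS]. Section 7a uses a linearization argument of the kind in [Ev].

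### b) Conventions

CONSTANTS AND NORMS: The symbol $c_0$ denotes a number greater than 1 that does not depend on the solution or on the ball under consideration. It can grow from line to line. In Sections 2c, 3 and 4a it can depend on a chosen point $p\in M_0$. Norms on $M$ come from a fixed proper embedding in a Euclidean space.

COORDINATES: Fix $x_0\in X$ and coordinates centered there with $\partial_a=\pm v_a$ at $x_0$. Absorb the signs into the forms $\Omega_{ab}$ that belong to $x_0$. All estimates take place in a small coordinate cube $U$ about the origin. The cube with center $x$ and side $2t$ is $Q(x,t)$.

REFLECTION: If $x_0\in\partial X$, take $x_n$ to be the distance to $\partial X$, with $\partial_n$ orthogonal to the other $\partial_a$. Extend $u$ and the metric to $x_n<0$ as even functions. The extensions are Lipschitz, and smooth on each closed half of $U$. Put $\varsigma_{ab}=\operatorname{sign}(x_n)$ if $b=n$. In all other cases, and whenever $x_0\notin\partial X$, put $\varsigma_{ab}=1$.

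CUT-OFF FUNCTIONS: Fix a smooth even function $\chi$ that equals 1 on $[-1,1]$, is supported in $(-2,2)$, and is non-increasing on $[0,\infty)$. The cut-off function of $Q(x,2t)$ is $\zeta(y)=\prod_a\chi((y_a-x_a)/t)$. Since $\zeta\ge0$, it obeys $|d\zeta|^2\le c_0t^{-2}\zeta$.

### c) Basic inequalities

A Lipschitz function $\phi$ on a ball $B_t$ of radius $t$ obeys

$$\int_{B_t}\phi^2\le c_0\Big(t^2\!\int_{B_t}|d\phi|^2+t\!\int_{\partial B_t}\phi^2\Big),\qquad t\!\int_{\partial B_t}\phi^2\le c_0\int_{B_t}(t^2|d\phi|^2+\phi^2).\tag{1.4}$$

By the Poincaré inequality, a Lipschitz map $u:B_t\to M_0$ has a value $q$ with

$$\int_{B_t}|u-q|^2\le c_0t^2\int_{B_t}|du|^2,\tag{1.5}$$

and likewise for cubes. Finally, let $\Phi$ be a function on $(-2,2)^{n-2}$ and let $Z$ be a measurable subset. The Sobolev and Hölder inequalities give

$$\int_Z|\Phi|\le c_0|Z|^{1/n}\int(|\Phi|+|d\Phi|).\tag{1.6}$$

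## 2. Consequences of the equation

### a) A second order equation

Put $\bar I_a=-I_a$ for $a\le3$ and $\bar I_4=1$, so that $\bar I_aI_b+\bar I_bI_a=2\delta_{ab}$. Write (1.1) in coordinates $w$ on $M$ and apply $\sum_b\bar I_bv_b$. The mixed second derivatives cancel, and the result is

$$\Delta w=\mathfrak q(x,w,dw),\qquad|\mathfrak q|\le c_0(|du|^2+1).\tag{2.1}$$

Here $\Delta=\operatorname{div}\operatorname{grad}$, and $\mathfrak q$ is smooth and a polynomial of degree at most 2 in $dw$.

Call coordinates $w=(w',w'')$ *adapted* if $L$ is the set $w''=0$ and $N$ is spanned along $L$ by the $w''$ directions. On $\partial X$, the vectors $du(v_1)$ and $du(v_2)$ lie in $TL$. Both $I_3I_1$ and $I_3I_2$ map $TL$ to $N$, so (1.1) gives $du(v_3)+I_3f\in N$. In adapted coordinates, therefore,

$$w''=0\quad\text{and}\quad\partial_nw'=\mathfrak f(x,w)\quad\text{on }\partial X,\tag{2.2}$$

with $\mathfrak f$ smooth.

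**Lemma 2.1**: *Let $u$ be a solution with $|du|\le D/r$ on $B(x,r)$, where $r$ is small. Then each $r^k|\nabla^ku|$ is bounded on $B(x,r/2)$ in terms of $D$ and $k$.*

*Proof*: Rescale to $r=1$. Balls of radius $1/(c_0(1+D))$ map into single charts, which can be taken adapted if the ball meets $\partial X$. The right side of (2.1) is bounded, and $\mathfrak f(x,w)$ is Lipschitz. The $L^p$ estimates for the Dirichlet and Neumann problems give $C^{1,1/2}$ bounds, and Schauder estimates give the rest. ∎

### b) The taming inequality

By (1.3) and the compactness of $M_0$, every $n$-tuple $\xi$ of vectors at a point $p\in M_0$ obeys

$$|\xi|^2\le c_0\sum_{a<b}\Omega_{ab}(\xi_a,\xi_b)+c_0\Big|\sum_aI_a(x_0,p)\xi_a\Big|^2.$$

For the coordinate derivatives of a solution, the last sum has norm at most $c_0(|x||du|+1)$. So if $U$ is small enough, then

$$c_0^{-1}|du|^2-c_0\le\sum_{a<b}\varsigma_{ab}\,\Omega_{ab}(\partial_au,\partial_bu)\quad\text{on }U.\tag{2.3}$$

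The signs $\varsigma_{ab}$ make this valid on the reflected half also.

Each 2-form $\varsigma_{ab}u^*\Omega_{ab}$ is closed on $U$ as a distribution. Indeed, the pull-back of a closed form by a Lipschitz map is closed. Multiplication by $\operatorname{sign}(x_n)$ preserves this when the form pulls back to zero on $\{x_n=0\}$, which is so if it vanishes on $L$.

### c) The function $h$

Fix $p\in M_0$ and a precompact chart $w:W\to\{|w|<3\}$ with $w(p)=0$. If $p\in L$, take it adapted. If $p\notin L$, take it disjoint from $L$. Write $W_\rho=\{|w|<\rho\}$.

Let $\vartheta$ be smooth and non-decreasing, with $\vartheta(t)=t$ for $t\le1$ and $\vartheta$ constant for $t\ge2$. Define $h=\vartheta(|w|)^2$ and extend it to $M$ as a constant. Then $h$ is smooth, $\sqrt h$ is Lipschitz, and $dh$ annihilates $N$.

On $W_1$, equation (2.1) gives $\Delta h(u)=2|dw|^2+2w\cdot\mathfrak q$. Fix $\rho\in(0,1)$ so small that $|2w\cdot\mathfrak q|\le|dw|^2+c_0$ on $W_\rho$. Let $e_{\rm far}$ equal $|du|^2$ where $u\notin W_\rho$, and zero elsewhere. Then

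$$\Delta h(u)\ge c_0^{-1}|du|^2-c_0e_{\rm far}-c_0,\qquad\text{and}\qquad|\partial_nh(u)|\le c_0\ \text{ on }\partial X.\tag{2.4}$$

The second inequality follows from (2.2).

## 3. The energy far from $p$

The following proposition controls the unfavorable term in (2.4).

**Proposition 3.1**: *Given $p\in M_0$ and $\delta>0$, there is $\eta>0$ such that if $Q(x,2t)\subset U$ and $u$ is a solution with*

$$t^{-n}\int_{Q(x,2t)}\big(t^2|du|^2+h(u)\big)\le\eta,\tag{3.1}$$

*then*

$$\int_{Q(x,t)}e_{\rm far}\le\delta\int_{Q(x,2t)}|du|^2+c_0t^n.$$

It is proved in Section 3c from two lemmas that do not use (1.1).

### a) Forms that vanish near $p$

Let $\psi:M\to[0,1]$ be smooth, supported in $W_1$, and equal to 1 on a ball $V=W_{\rho'}$. Given a closed 2-form $\Omega$, let $\lambda$ be its primitive on $W$ defined by the radial homotopy. Then $|\lambda|\le c_0|w|$ on $W_1$. If $\Omega$ vanishes on $L$, then so does $\lambda$, because $L\cap W$ is linear or empty. Put

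$$\Omega'=\Omega-d(\psi\lambda)=(1-\psi)\Omega-d\psi\wedge\lambda.\tag{3.2}$$

This form is closed and is zero on $V$. It vanishes on $L$ if $\Omega$ does.

**Lemma 3.2**: *There is $m_0>0$, depending on $\psi$, with the following property. Let $\varphi$ be a smooth map from a rectangle $R$ to $M_0$ with $\int_R|d\varphi|^2\le m_0$. Then $\int_R\varphi^*\Omega'=0$ in each of these cases:*

- *$\varphi$ maps $\partial R$ into $V$.*
- *$\varphi$ maps one side into $L$ and the other three into $V$, and $\Omega$ vanishes on $L$.*

*Proof*: Choose a compact submanifold $M_1\subset M$ of codimension zero whose interior contains $M_0\cup\overline W$ and whose boundary is transverse to $L$.

In the first case, add to $\varphi$ the radial cone over $\varphi|_{\partial R}$. The cone lies in $V$, and the result is an integral cycle $\Sigma$ in $M_1$. Choose closed forms $\Upsilon_1,\dots,\Upsilon_k$ with integer periods that give a basis of $H^2(M_1;\mathbb R)$. Since $\Upsilon_j'$ is cohomologous to $\Upsilon_j$ and is zero on $V$,

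$$\langle\Upsilon_j,\Sigma\rangle=\int_R\varphi^*\Upsilon_j'.$$

This is an integer of absolute value at most $m_0\sup|\Upsilon_j'|$, so it is zero when $m_0$ is small. Thus $\Sigma$ is zero in real homology, and $\int_R\varphi^*\Omega'=\langle\Omega',\Sigma\rangle=0$.

In the second case, add the cone over the three sides. Its two radial edges lie in $L$, so the result is a cycle relative to $L\cap M_1$. Repeat the argument with forms $\Upsilon_j$ that vanish on $L$ and give an integral basis of $H^2(M_1,L\cap M_1;\mathbb R)$. ∎

### b) Slices

**Lemma 3.3**: *There is $C>1$, depending on $p$ and $\psi$, with the following property. Suppose that (3.1) holds with $\eta<1/C$, and let $\zeta$ be the cut-off function of $Q(x,2t)$. Then for each $a<b$,*

$$\Big|\int\zeta\,\varsigma_{ab}\,\Omega'_{ab}(\partial_au,\partial_bu)\Big|\le C\eta^{1/(2n)}\int_{Q(x,2t)}|du|^2.$$

*Proof*: Translate and rescale so that the cube is $(-2,2)^n$. Let $\mathcal E$ be the energy on this cube, and put $\sigma=\varsigma_{ab}u^*\Omega'_{ab}$. As in Section 2b, $d\sigma=0$. Also $|\sigma|\le C|du|^2$.

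Write $s=(s_1,s_2)$ for the coordinates $(x_a,x_b)$ and $z$ for the others. Define

$$\Phi(z)=\int\chi(s_1)\chi(s_2)\,\sigma(\partial_a,\partial_b)\,ds,\qquad m(z)=\int\big(|du|^2+h(u)\big)\,ds.$$

It suffices to prove that $\int|\Phi|\le C\eta^{1/(2n)}\mathcal E$. Let $Z$ be the set where $m>\sqrt\eta$. By (3.1), $|Z|\le\sqrt\eta$. The proof has two parts.

*Part 1*: Fix $z\notin Z$. For $\tau\in[1,2]^2$, let $R_\tau$ be the rectangle $\{|s_1|\le\tau_1,\ |s_2|\le\tau_2\}$ in the slice over $z$. Then

$$\Phi(z)=\int_{[1,2]^2}\chi'(\tau_1)\chi'(\tau_2)\Big(\int_{R_\tau}\sigma\Big)d\tau.\tag{3.3}$$

Suppose that $u(\partial R_\tau)\subset V$ and $\sqrt\eta\le m_0$. Then $\int_{R_\tau}\sigma=0$. If $R_\tau$ does not cross the reflecting hyperplane, this is the first case of Lemma 3.2. If it does cross, then $b=n$, and the second case applies to each of its two pieces.

The remaining $\tau$ form a small set. On a coordinate segment $\gamma$ that crosses the slice, $\sup_\gamma h(u)\le c_0\int_\gamma(|du|^2+h(u))$, because $\sqrt h$ is Lipschitz. If $u(\gamma)$ leaves $V$, this supremum is at least $\rho'^2$. By Fubini's theorem, the set of $\tau$ with $u(\partial R_\tau)\not\subset V$ has measure at most $Cm(z)\le C\sqrt\eta$. So (3.3) gives $|\Phi(z)|\le C\sqrt\eta\int|du|^2ds$, and the integral of $|\Phi|$ over the complement of $Z$ is at most $C\sqrt\eta\,\mathcal E$.

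*Part 2*: Let $\partial_j$ be one of the $z$ directions. Since $\sigma$ is closed,

$$\partial_j\,\sigma(\partial_a,\partial_b)=\partial_a\,\sigma(\partial_j,\partial_b)-\partial_b\,\sigma(\partial_j,\partial_a).$$

Insert this in the definition of $\Phi$ and integrate by parts in $s$. The result is $\int(|\Phi|+|d\Phi|)\le C\mathcal E$. Now (1.6) gives $\int_Z|\Phi|\le C\eta^{1/(2n)}\mathcal E$. ∎

### c) Proof of Proposition 3.1

Given $\delta_1>0$, choose $\psi$ supported in $W_\rho$ with $|d\psi|\le\delta_1/|w|$. A slowly varying function of $\log|w|$ will do, provided that $\rho'$ is small enough. Then $|d\psi\wedge\lambda|\le c_0\delta_1$. Multiply (2.3) by $1-\psi(u)$ and use (3.2) to get

$$\sum_{a<b}\varsigma_{ab}\,\Omega'_{ab}(\partial_au,\partial_bu)\ge c_0^{-1}e_{\rm far}-c_0\delta_1|du|^2-c_0,$$

with $c_0$ independent of $\delta_1$. Multiply by $\zeta$ and integrate. By Lemma 3.3,

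$$\int_{Q(x,t)}e_{\rm far}\le c_0\big(\delta_1+C\eta^{1/(2n)}\big)\int_{Q(x,2t)}|du|^2+c_0t^n.$$

Choose first $\delta_1$ and then $\eta$. ∎

## 4. The functions $K$ and $E$

Fix $x\in U$, and let $B_t$ be the ball of radius $t$ about $x$ for the constant metric that agrees with the Riemannian one at $x$. Put $\Lambda=8n$. Since $U$ is small, $B_t\subset Q(x,2t)$ and $Q(x,4t)\subset B_{\Lambda t}$. Define

$$K(t)^2=t^{1-n}\int_{\partial B_t}h(u),\qquad E(t)=t^{2-n}\int_{B_t}|du|^2.$$

Up to a constant factor, $\int_0^rE(t)\,dt/t$ is the integral of $|du|^2$ against the Dirichlet Green's function of $B_r$ with pole at $x$.

**Proposition 4.1**: *For each $p\in M_0$ there is $\kappa_p>1$ with the following property. Let $u$ be a solution, suppose that $B_{\Lambda r}\subset U$, and put*

$$\beta=r+\sup_{r/2\le t\le\Lambda r}\big(K(t)^2+E(t)\big).$$

*If $\beta<1/\kappa_p$, then for all $s\in(0,r]$,*

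$$K(s)^2+E(s)+\int_0^rE(t)\,\frac{dt}t\le\kappa_p\beta.$$

The next proposition is a corollary, and it takes the place of the monotonicity formula.

**Proposition 4.2**: *Given $\varepsilon>0$, there is $\eta>0$ with the following property. If $u$ is a solution, $B_{\Lambda r}\subset U$, $r\le\eta$ and $E(\Lambda r)\le\eta$, then $E(s)\le\varepsilon$ for all $s\le\Lambda r$.*

### a) Proof of Proposition 4.1

The proof has three parts.

*Part 1*: The derivative of $K^2$ is $t^{1-n}$ times the integral over $\partial B_t$ of the radial derivative of $h(u)$. The Riemannian metric differs from the constant one by at most $c_0t$ on $B_t$. So this integral differs from the Riemannian flux of $\operatorname{grad}h(u)$ by at most $c_0t\int_{\partial B_t}|du|$.

Compute the flux with the divergence theorem and (2.4), treating the two sides of the reflecting hyperplane separately. The hyperplane contributes at most $c_0t^{n-1}$ in absolute value. The result is

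$$t\frac{d}{dt}K^2\ge c_0^{-1}E(t)-c_0t^{2-n}\int_{B_t}e_{\rm far}-c_0t-c_0t^{3-n}\int_{\partial B_t}|du|.\tag{4.1}$$

*Part 2*: Let $\delta\in(0,1)$ be a number to be fixed below. By the first inequality in (1.4) with $\phi=\sqrt{h(u)}$, and by Proposition 3.1 for the cube $Q(x,4t)$, there is $\eta_1\in(0,1)$ such that

$$K(\Lambda t)^2+E(\Lambda t)\le\eta_1\quad\text{implies}\quad t^{2-n}\int_{B_t}e_{\rm far}\le\delta E(\Lambda t)+c_0t^2.\tag{4.2}$$

Assume that $\beta<\eta_1$. Define $r_*$ to be the infimum of those $s>0$ such that $K^2+E\le\eta_1$ on $[s,\Lambda r]$. Then $r_*<r/2$.

Fix $s\in(r_*,r]$. The conclusion of (4.2) holds for every $t\in[s,r]$. Insert it in (4.1), divide by $t$, and integrate from $s$ to $r$. The last term of (4.1) contributes at most

$$c_0\int_{B_r-B_s}|y-x|^{2-n}|du|\le c_0\sum_{t=2^{-k}r\ge s}t\,E(t)^{1/2}\le c_0r.$$

Therefore

$$K(s)^2+c_0^{-1}\int_s^rE\,\frac{dt}t\le K(r)^2+c_0\delta\int_{\Lambda s}^{\Lambda r}E\,\frac{dt}t+c_0r\le c_0\delta\int_s^rE\,\frac{dt}t+c_0\beta.$$

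Here $c_0$ does not depend on $\delta$. Fix $\delta$ so that the integral on the right can be absorbed on the left. This gives

$$K(s)^2+\int_s^rE\,\frac{dt}t\le c_0\beta\quad\text{for }s\in(r_*,r].\tag{4.3}$$

*Part 3*: Since $t^{n-2}E(t)$ is non-decreasing, $E(s)\le c_0\int_s^{2s}E\,dt/t$. So (4.3) gives $K^2+E\le c_0\beta$ on $(r_*,r/2]$. The same bound holds on $[r/2,\Lambda r]$ by the definition of $\beta$.

If $c_0\beta<\eta_1$, then the continuity of $K$ and $E$ forces $r_*=0$. The proposition now follows from (4.3). ∎

### b) Proof of Proposition 4.2

Let $q\in M_0$ be the point given by (1.5) for $B_{\Lambda r}$. For any $p\in M_0$, the corresponding function $h$ is at most a multiple of $|\cdot-p|^2$ on $M_0$. So the second inequality in (1.4) shows that the number $\beta$ for $p$ is at most $C_p(\eta+|q-p|^2)$, with $C_p$ depending only on $p$.

Choose $\eta_p>0$ with $2C_p\eta_p\kappa_p<\min(1,\varepsilon)$. Cover $M_0$ by finitely many of the sets $\{|\cdot-p|^2<\eta_p\}$. If $\eta$ is smaller than the corresponding numbers $\eta_p$, then Proposition 4.1 applies for one of these points and gives $E(s)\le\varepsilon$ for $s\le r$. For $s\in[r,\Lambda r]$, use $E(s)\le\Lambda^{n-2}\eta$. ∎

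## 5. Proof of Theorem 1.3

With Proposition 4.2 available, the rest is the point selection argument used for harmonic maps in [Sc]. Balls in $X$ and balls in $U$ are comparable, as are the energies on them, so it is enough to work in $U$. It is also enough to prove that $|du|(x)\le1/r$, since this can then be applied about each point of $B(x,r/2)$ with a larger $\kappa$.

Suppose that this fails. Then there are solutions $u_\nu$, points $x_\nu$ in a compact subset of $U$, and radii $r_\nu\to0$ with

$$r_\nu^{2-n}\int_{B(x_\nu,r_\nu)}|du_\nu|^2\to0\quad\text{and}\quad r_\nu|du_\nu|(x_\nu)>1.$$

Let $y_\nu$ maximize $(\tfrac12r_\nu-|y-x_\nu|)\,|du_\nu|(y)$. The maximum exceeds $\frac12$. Put $s_\nu=1/(4|du_\nu|(y_\nu))$. Then $s_\nu$ is less than half the distance from $y_\nu$ to $\partial B(x_\nu,r_\nu/2)$, and so $|du_\nu|\le1/(2s_\nu)$ on $B(y_\nu,s_\nu)$.

Lemma 2.1 now shows that $|du_\nu|\ge1/(8s_\nu)$ on $B(y_\nu,s_\nu/c_0)$. Thus $s_\nu^{2-n}\int_{B(y_\nu,s_\nu)}|du_\nu|^2\ge c_0^{-1}$. But Proposition 4.2, with center $y_\nu$ and $\Lambda r=r_\nu/3$, says that this quantity tends to zero. ∎

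## 6. Proof of Theorem 1.2

### a) The set $S$

Pass to a subsequence such that $u_\nu$ converges weakly in $L^2_{1;loc}$ to a map $u$, and $|du_\nu|^2d\mathrm{vol}$ converges to a Radon measure $\mu$. The space of continuous 2-forms over $M_0$ is separable, so it can also be arranged that $u_\nu^*\Omega$ converges for every 2-form $\Omega$. The limit $\sigma_\Omega$ is a 2-form with measure coefficients, and $|\sigma_\Omega|\le c_0\sup_{M_0}|\Omega|\,\mu$.

Let $S$ be the set of points with no neighborhood on which $\{|du_\nu|\}$ is bounded. It is closed. Lemma 2.1 gives the smooth convergence on $X-S$.

By Theorem 1.3, $\mu(\overline B(x,r))\ge r^{n-2}/\kappa$ for all $x\in S$ and $r<1/\kappa$, with $\kappa$ locally uniform. The Vitali covering lemma then gives, locally,

$$\mathcal H^{n-2}|_S\le c_0\,\mu.\tag{6.1}$$

In particular, $S$ has locally finite $\mathcal H^{n-2}$ measure.

### b) Rectifiability

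Without a monotonicity formula, $\mu$ is not known in advance to have a density at points of $S$. The next lemma makes this unnecessary.

**Lemma 6.1**: *Let $\sigma$ be a closed 2-form on $U$ with measure coefficients. Let $Z\subset U$ be a Borel set whose image in $\mathbb R^n/\Pi$ has Lebesgue measure zero for almost every 2-plane $\Pi$. Then $|\sigma|(Z)=0$.*

*Proof*: Fix such a plane, and let $\sigma_\Pi$ be the component of $\sigma$ along it. If $\phi$ is smooth and compactly supported, then the calculation in Part 2 of the proof of Lemma 3.3 shows that the push-forward of $\phi\sigma_\Pi$ to $\mathbb R^n/\Pi$ has derivatives that are finite measures. This push-forward is therefore absolutely continuous.

Absolute continuity is preserved under limits of $\phi$ in $L^1(|\sigma_\Pi|)$. So the push-forward of the restriction of $|\sigma_\Pi|$ to any compact set is absolutely continuous, and $|\sigma_\Pi|(Z)=0$. Apply this to finitely many planes whose bivectors span $\wedge^2\mathbb R^n$. ∎

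The limits of the forms $\varsigma_{ab}u_\nu^*\Omega_{ab}$ along a subsequence are closed. By (2.3), their total variations bound the restriction of $\mu$ to any Lebesgue null set, up to a constant. So $\mu(Z)=0$ for every $Z$ as in Lemma 6.1.

This applies when $\mathcal H^{n-2}(Z)=0$. Hence $\mu|_S=\theta\,\mathcal H^{n-2}|_S$, and $\theta\ge c_0^{-1}$ by (6.1). By the Besicovitch-Federer projection theorem [Ma, Theorem 18.1], it also applies to the purely unrectifiable part of $S$. That part then has $\mathcal H^{n-2}$ measure zero by (6.1). Since $\mu=|du|^2d\mathrm{vol}$ off $S$, this proves the second and third bullets.

### c) The class $\alpha$

For each closed 2-form $\Omega$ defined near $M_0$, the preceding results give

$$\sigma_\Omega=u^*\Omega+t_\Omega\,\mathcal H^{n-2}|_S$$

for some 2-form valued function $t_\Omega$ on $S$.

At almost every $x\in S-\partial X$, the $(n-2)$-dimensional blow-ups of $\mu$ converge to $\theta(x)\mathcal H^{n-2}|_P$, where $P$ is the tangent space of $S$. Likewise, those of $\sigma_\Omega$ converge to $t_\Omega(x)\mathcal H^{n-2}|_P$. By separability, this holds for all $\Omega$ at once. The latter limit is closed, so $t_\Omega(x)$ has zero wedge product with each covector that annihilates $P$. Thus $t_\Omega(x)=c_\Omega\varpi(x)$ for a number $c_\Omega$.

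Fix such a point and use normal coordinates there. A diagonal argument gives rescalings $\bar u_j(y)=u_{\nu_j}(r_jy)$, with $r_j\to0$, whose energy measures and pull-backs have these same limits. By Theorem 1.3, their derivatives are locally bounded on $\mathbb R^n-P$. Their energy tends to zero on compact subsets of this connected set. So a subsequence converges locally uniformly there to a constant $p$.

For $z\in P$ with $|z|\le1$, let $D_z$ be the unit disk centered at $z$ and normal to $P$, oriented by $\varpi$. Cap off $\bar u_j|_{D_z}$ with a cone in a chart about $p$. This gives a sphere in a fixed compact submanifold $M_1\supset M_0$ of codimension zero. Its class $\alpha_j\in H_2(M_1;\mathbb R)$ does not depend on $z$. The area of the cone tends to zero, so

$$\int_{D_z}\bar u_j^*\Omega=\langle\Omega,\alpha_j\rangle+o(1)$$

uniformly in $z$. Integration in $z$ shows that $\langle\Omega,\alpha_j\rangle\to c_\Omega$.

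The $\alpha_j$ lie in a lattice, so they are eventually constant. Let $\alpha(x)$ be their image in $H_2(M;\mathbb R)$. Finally, the limit of (2.3) for the maps $\bar u_j$, with $x_0=x$, reads

$$c_0^{-1}\theta(x)\le\sum_{a<b}\varpi(v_a,v_b)\langle\Omega_{ab},\alpha(x)\rangle.$$

This proves the fourth bullet. If $\partial X=\emptyset$ and the $\Omega_{ab}$ vanish on spheres, it forces $\mathcal H^{n-2}(S)=0$. No energy is then lost, so the convergence is strong. ∎

## 7. A generalization and two examples

### a) General tamed systems

Let $X$ have any dimension $n\ge3$ and no boundary. Let $A$ be a smooth linear map from $T^*X\otimes TM$ to a vector bundle over $X\times M$, and let $f$ be a smooth section of that bundle. Call the system

$$A(x,u)\,du=f(x,u)\tag{7.1}$$

*tamed* if (1.3) holds with its condition on $\xi$ replaced by $A(x,p)\xi=0$.

**Theorem 7.1**: *Theorems 1.2 and 1.3 hold for smooth solutions of a tamed system (7.1) with image in $M_0$.*

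*Proof*: Inequality (2.3) and Lemma 3.3 hold as before. Sections 5 and 6 need in addition only Lemma 2.1 and Proposition 4.2.

*Part 1*: The left side of (1.3) is zero when $\xi$ has rank one. So $A$ has injective symbol. In coordinates, write (7.1) as $\sum_bA_b\partial_bw=f$. Then

$$\sum_{a,b}\partial_a(A_a^*A_b\partial_bw)=\sum_a\partial_a(A_a^*f),$$

and this system obeys the Legendre-Hadamard condition. Its coefficients are Lipschitz when $w$ is. So Lemma 2.1 follows from Schauder estimates.

*Part 2*: Define $E$ with cubes in place of balls. The claim is that there are $\gamma\in(0,\frac14)$ and $\eta>0$ such that

$$r\le\eta\ \text{ and }\ E(r)\le\eta\quad\text{imply}\quad E(\gamma r)\le\tfrac12E(r)+r.\tag{7.2}$$

For $r\le\eta/2$, iteration gives $E(\gamma^kr)\le\max(E(r),2r)$ for all $k$. Proposition 4.2 follows.

Fix $\gamma$, and suppose that (7.2) fails along a sequence with $r_\nu\to0$ and $E_\nu=E(r_\nu)\to0$. Failure implies $r_\nu\le\gamma^{2-n}E_\nu$, so $r_\nu^2=o(E_\nu)$. Rescale the cubes to $Q(0,1)$, and let $q_\nu$ be given by (1.5). After passing to a subsequence, $q_\nu\to p$ and the centers converge to a point $x$. Also, $(u_\nu-q_\nu)/\sqrt{E_\nu}$ converges, weakly in $L^2_1$ and strongly in $L^2$, to a map $v$ with energy at most 1.

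The derivative of $v$ takes values in $T_pM$ and obeys $A(x,p)\,dv=0$. Hence $|dv|\le c_0$ on $Q(0,\frac12)$. It follows that $u_\nu$ has a value $q_\nu'$ with

$$\int_{Q(0,2\gamma)}|u_\nu-q_\nu'|^2\le\big(c_0\gamma^{n+2}+o(1)\big)E_\nu,\tag{7.3}$$

and then $q'_\nu\to p$.

*Part 3*: Choose the chart about $p$ and the function $\psi$ of Section 3a with bounds that are uniform over $M_0$. For $\Omega=\Omega_{ab}$, let $\lambda_\nu$ be the 1-form with constant coefficients that equals $\lambda$ at $q_\nu'$. Then $\lambda_\nu\to0$, and

$$\Omega=\Omega'+d\psi\wedge\lambda_\nu+d\big(\psi(\lambda-\lambda_\nu)\big).$$

Insert this in the rescaled form of (2.3), multiply by the cut-off function of $Q(0,2\gamma)$, and integrate. The first term contributes $o(E_\nu)$ by Lemma 3.3. The second term contributes $o(E_\nu)$, as does the additive constant, which is now $c_0r_\nu^2$. After an integration by parts, the third contributes at most $c_0\int|d\zeta||u_\nu-q_\nu'||du_\nu|$. Since $|d\zeta|^2\le c_0\gamma^{-2}\zeta$, this gives

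$$\int\zeta|du_\nu|^2\le c_0\gamma^{-2}\int_{Q(0,2\gamma)}|u_\nu-q_\nu'|^2+o(E_\nu).$$

With (7.3), it follows that $E(\gamma r_\nu)\le(c_0\gamma^2+o(1))E_\nu$. Here $c_0$ does not depend on $\gamma$, so this is a contradiction once $c_0\gamma^2<\frac12$. ∎

### b) Theorem 1.3 fails without taming

Let $i_1,i_2,i_3$ denote left multiplication by the unit quaternions on $\mathbb H^2$. Choose an embedded 3-sphere $\Sigma\subset\mathbb H\times\{0\}$ that agrees with $\operatorname{Im}\mathbb H$ near 0. Choose a diffeomorphism $u:\mathbb R^3\to\Sigma-\{0\}$ that equals $x/|x|^3$ for large $|x|$. It has finite energy. For large $|x|$ it obeys $\sum_ai_a\partial_au=0$, because $x/|x|^3$ has zero divergence and curl.

The linear maps $\xi:\mathbb R^3\to\mathbb H^2$ with $\sum_ai_a\xi_a=0$ form a 16-dimensional space, in which the non-injective ones have codimension 6. So there is a smooth family $\xi(x)$ of injective ones that equals $du$ for large $|x|$. Since $\pi_2(O(5))=0$, there is a smooth map $G:\Sigma\to GL(8;\mathbb R)$, equal to 1 near 0, with $G(u)\,du=\xi$.

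Extend $G$ to a tubular neighborhood $M$ of $\Sigma$, and put $I_a=G^{-1}i_aG$. Then each map $u(\nu x)$ solves (1.1) with $f=0$ and has image in $\Sigma$. Its energy is $O(1/\nu)$, yet its derivative at the origin is unbounded as $\nu\to\infty$.

### c) A bubble that is not a sphere

Write points of $\mathbb R^3$ as $(s,z)$ with $s\in\mathbb R^2$. Let $M'$ be the Eguchi-Hanson space. Let $u_0:\mathbb R^2\cup\{\infty\}\to M'$ be its embedded holomorphic sphere, with the complex structures labeled so that $I_1\partial_1u_0+I_2\partial_2u_0=0$.

Let $k$ be the positive, decaying Bessel function for which $k(|s|)\cos z$ is harmonic where $s\ne0$. The gradient of this harmonic function is an $\operatorname{Im}\mathbb H$-valued solution $\phi_\infty$ of $\mathcal D\phi=0$, where $\mathcal D=\sum_ai_a\partial_a$. Let $\chi_1(s)$ equal 0 near the origin and 1 for $|s|\ge1$, and put

$$\phi=\big(\chi_1\phi_\infty,\,(1-\chi_1)e^{iz}\big)\in\mathbb H^2,\qquad u=(u_0,\delta\phi):\mathbb R^3\to M=M'\times\mathbb H^2.$$

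For each $s$, the map $\phi(s,\cdot)$ embeds the circle $\mathbb R/2\pi\mathbb Z$. So $u$ induces an embedding of $\mathbb R^2\times\mathbb R/2\pi\mathbb Z$ with precompact image.

Let $\ell(s)$ be a smooth family of covectors on $M'$ with $\ell(\partial_1u_0)=1$ and $\ell(\partial_2u_0)=0$. Along the image of $u$, define an automorphism of $TM$ by

$$G=1-\delta\,(0,i_1^{-1}\mathcal D\phi)\otimes\ell.$$

Then $\sum_aI_aG\,\partial_au=0$ for the product hyperkähler structure. Since $G=1$ where $|s|\ge1$, it extends smoothly to $M$ with $|G-1|\le c_0\delta$. If $\delta$ is small, the structures $G^{-1}I_aG$ are tamed by the product Kähler forms, and $u$ solves their Fueter equation.

The solutions $u(\nu x)$ have locally bounded energy, and their set $S$ is the $z$-axis. Since $u$ tends to a constant as $|s|\to\infty$, every non-constant limit of rescalings of this sequence in $C^\infty_{loc}(\mathbb R^3)$ is a translate of a dilate of $u$. Such a limit is an immersion of $\mathbb R^3$, so it does not factor through a 2-sphere.
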